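\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title[Compactness of CMC Surfaces without Area Bound]{Compactness of Constant Mean Curvature Surfaces without Area Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We remove the area hypothesis from Sun's compactness theorem for embedded constant mean curvature surfaces in a closed three manifold with positive Ricci curvature. The main step is to show that such a surface, with genus $g$ and mean curvature $H\geq0$, has area at most $C(1+H+\min\{g/\log(2+g),\sqrt{g/H}\})$, where $C$ depends only on the ambient manifold. For minimal surfaces this improves the linear area bound of Choi and Wang. We also obtain an area bound for separating surfaces with $H>0$ in every closed three manifold.
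\end{abstract}

\maketitle

\section{Introduction}
Let $M$ be a closed connected Riemannian three manifold and let $\Sigma\subset M$ be a closed embedded surface, possibly disconnected. We call $\Sigma$ a constant mean curvature (CMC) surface if its mean curvature vector, the trace of the second fundamental form, has constant length $H\geq0$. The genus of $\Sigma$ is $g=\frac12\dim H_1(\Sigma;\mb Z_2)$. We write $|\cdot|$ for area or volume.

When $M$ has positive Ricci curvature, Choi-Schoen \cite{CS} showed that the embedded minimal surfaces of a given genus form a compact set. Sun \cite{Sun} proved a version for CMC surfaces which assumes bounds on the mean curvature, the genus and the area, and he raised the problem of removing the last bound. We solve this problem.

\begin{theorem}\label{T:main}
Let $M$ be a closed three manifold with positive Ricci curvature. Let $\Sigma_i\subset M$ be closed connected embedded CMC surfaces such that
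\begin{enumerate}
\item their mean curvatures $H_i$ are uniformly bounded,
\item their genera are uniformly bounded.
\end{enumerate}
Then their areas are uniformly bounded. A subsequence converges smoothly and graphically, away from a finite set $\mc S$, to a closed smoothly immersed CMC surface $\Sigma$, and one of the following holds:
\begin{enumerate}
\item[(a)] $\Sigma$ is self-touching, the multiplicity is one, and $\mc S$ consists of neck pinching points;
\item[(b)] $\Sigma$ is an embedded minimal surface and the multiplicity is two.
\end{enumerate}
If $M$ is simply connected and (b) holds, then $H_i>0$ for large $i$, and the volume of the mean convex side of $\Sigma_i$ tends to $|M|$.
\end{theorem}

The terminology is that of \cite{Sun}. Near each of its non-embedded points, a {\bf self-touching} surface consists of two disks, one lying on one side of the other; embedded surfaces are included. A {\bf neck pinching} point is a touching point at which the two corresponding sheets of $\Sigma_i$ are joined by a shrinking neck. The examples in section \ref{S:examples} show that none of the remaining hypotheses can be dropped.

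\subsection{Area Estimate}
The new ingredient in Theorem \ref{T:main} is the following bound. It holds for all values of $H$ and $g$, with a single constant.

\begin{theorem}\label{T:area}
Let $M$ be a closed three manifold with positive Ricci curvature. There is $C=C(M)$ such that every closed embedded CMC surface $\Sigma\subset M$ satisfies
\begin{equation}\label{E:area}
|\Sigma|\leq C\left(1+H+\min\left\{\frac{g}{\log(2+g)},\ \sqrt{\frac gH}\right\}\right).
\end{equation}
When $H=0$ the minimum means its first entry.
\end{theorem}

For minimal surfaces, the eigenvalue estimate of Choi-Wang \cite{CW} and the inequality of Yang-Yau \cite{YY} give $|\Sigma|\leq C(1+g)$. Theorem \ref{T:area} shows that the area is in fact sublinear in the genus. To our knowledge this is new even in the round $\mb S^3$. We expect the optimal growth in the genus to be $\sqrt g$. The estimate (\ref{E:area}) gives this growth when $H$ is bounded away from zero, but we do not reach it as $H\to0$; see Conjecture \ref{C:sqrt}.

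When $H>0$ the curvature assumption can be replaced by a separation assumption. We say that $\Sigma$ {\bf bounds a mean convex region} $\Omega$ if $\Omega$ is an open set with boundary $\Sigma$, lying locally on one side of $\Sigma$, and the mean curvature vector is $H\nu$, where $\nu$ is the unit normal pointing into $\Omega$. Every connected separating CMC surface bounds such a region.

\begin{theorem}\label{T:general}
Let $M$ be any closed three manifold. There is $C=C(M)$ such that every closed embedded CMC surface with $H>0$ which bounds a mean convex region $\Omega$ satisfies
\begin{equation}\label{E:general}
|\Sigma|\leq C\left(\Big(H+\frac1H\Big)|\Omega|+\sqrt{\frac{g\,|\Omega|}{H}}\right).
\end{equation}
\end{theorem}

The closest earlier results on the area of non-minimal CMC surfaces are the following. Meeks-Tinaglia \cite{MT18} bounded the area in a flat three torus in terms of the genus, for $H$ in a compact subinterval of $(0,\infty)$. Their proof is by contradiction. They also show that these surfaces bound mean convex regions, so Theorem \ref{T:general} gives an effective form of their estimate. As far as we recall, they have announced a similar bound in homology three spheres, for the same range of $H$. Related bounds in hyperbolic manifolds are studied by Jiang \cite{Jia}. Bourni-Sharp-Tinaglia \cite{BST} and Saturnino \cite{Sat} bounded the area when $\pi_1(M)$ is finite, assuming a bound on the Morse index and a positive lower bound on $H$. Theorem \ref{T:area} needs neither assumption.

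\subsection{Inscribed Radius}
The route suggested in \cite{Sun} is a lower bound for the first eigenvalue of $\Sigma$. That eigenvalue tends to zero whenever pinching necks disconnect the limit, so we work instead with the inscribed radius $r$ on the mean convex side.

Where $r$ is not small and the curvature is bounded, area is controlled by volume. This is the one-sided neighbourhood argument of Meeks-Tinaglia \cite{MT11,MT18}. Where $r$ is small compared with the radius of curvature, we prove
\[
\hat\Delta r\leq-(H+\kappa r)(1+|\hat\nabla r|^2),\qquad \kappa=\min\Ric,
\]
for a metric on $\Sigma$ comparable to the induced one. This yields a stability type inequality on the thin part of $\Sigma$. We test it with a logarithmic cutoff in the curvature, whose energy is controlled by the Gauss-Bonnet theorem. No description of the regions of large curvature is needed.

Differential inequalities for the inscribed radius go back to Andrews \cite{And} and Brendle \cite{Bre13,Bre15}, and were applied to CMC tori by Andrews-Li \cite{AL}. Recently Niu \cite{Niu} combined the inscribed radius with a weighted volume estimate in work on do Carmo's question. The form used here is convenient because it has divergence structure and no error terms from the curvature of $\Sigma$ or of $M$.

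\subsection{Organization of the Paper}
Section \ref{S:curv} constructs the cutoff function. Section \ref{S:radius} proves the inequality for the inscribed radius, with one computation left to the appendix. Section \ref{S:area} proves Theorems \ref{T:area} and \ref{T:general}, and section \ref{S:compact} proves Theorem \ref{T:main}. Section \ref{S:examples} contains examples and a conjecture.

Throughout, $C$ and $c$ are positive constants depending only on $M$, and $\kappa\in\mb R$ is the minimum of $\Ric$ on unit vectors.

\section{Curvature Estimate}\label{S:curv}
In this section $M$ is any closed three manifold and $\Sigma$ is a closed two-sided CMC surface with second fundamental form $A$. We set
\[
b=\sqrt{1+|A|^2},\qquad E=\int_\Sigma b^2 .
\]

\subsection{Tools for Curvature Estimate}
The Gauss equation reads $|A|^2=H^2+2\sec_M(T\Sigma)-2K_\Sigma$. Since $\chi(\Sigma)\geq-2g$, the Gauss-Bonnet theorem gives
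\begin{equation}\label{E:GB}
E\leq C(1+H^2)|\Sigma|+8\pi g .
\end{equation}

In a space form, the Hopf differential shows that the logarithm of the norm of the trace-free part of $A$ has Laplacian $2K_\Sigma$ away from umbilic points. The next lemma is a substitute for this identity.

\begin{lemma}\label{L:simons}
We have $\Delta_\Sigma\log b\geq-Cb^2$.
\end{lemma}

\begin{proof}
As $H$ is constant, Simons' identity \cite{Sim} has the form
\[
\Delta_\Sigma A=HA^2-|A|^2A+\Rm*A+\nabla\Rm,
\]
where the last two terms stand for contractions of the ambient curvature tensor and its derivative. Using $H^2\leq2|A|^2$ we get $|\Delta_\Sigma A|\leq Cb^3$. Hence
\begin{equation}\label{E:logb}
\Delta_\Sigma\log b=\frac{|\nabla A|^2+\langle A,\Delta_\Sigma A\rangle-2|\nabla b|^2}{b^2}\geq\frac{|\nabla A|^2-2|\nabla b|^2}{b^2}-Cb^2 .
\end{equation}

Fix $x\in\Sigma$ and take an orthonormal frame which diagonalizes $A$ at $x$ and has vanishing covariant derivative at $x$. Write $A_{11}=\frac H2+p$, $A_{22}=\frac H2-p$ and $A_{12}=q$, so that $q(x)=0$. The Codazzi equation says that $\nabla q$ differs from $(\nabla_2p,-\nabla_1p)$ at $x$ by a vector of length at most $C_0=C_0(M)$. Therefore, at $x$,
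\[
|\nabla A|^2=2|\nabla p|^2+2|\nabla q|^2\geq4|\nabla p|^2-4C_0|\nabla p| .
\]
Also $b\nabla b=2p\nabla p$ and $2p^2\leq b^2-1$, so $2|\nabla b|^2\leq4(1-b^{-2})|\nabla p|^2$. Subtracting,
\[
|\nabla A|^2-2|\nabla b|^2\geq4b^{-2}|\nabla p|^2-4C_0|\nabla p|\geq-C_0^2b^2 .
\]
The lemma follows from (\ref{E:logb}) and $b\geq1$.
\end{proof}

\subsection{Logarithmic Cutoff}
We can now cut off the set where the curvature is large, at a small cost in energy.

\begin{lemma}\label{L:cutoff}
For any $\Lambda,T>0$ there is a Lipschitz function $\varphi:\Sigma\to[0,1]$, equal to $1$ on $\{b\leq\Lambda\}$ and to $0$ on $\{b\geq e^T\Lambda\}$, such that
\[
\int_\Sigma|\nabla\varphi|^2\leq\frac{CE}{T}.
\]
\end{lemma}

\begin{proof}
Let $\varphi=1-T^{-1}\log(b/\Lambda)$ on $\{\Lambda<b<e^T\Lambda\}$, with the prescribed values elsewhere. By Lemma \ref{L:simons},
\[
T\int_\Sigma|\nabla\varphi|^2=\int_\Sigma\langle\nabla(1-\varphi),\nabla\log b\rangle=-\int_\Sigma(1-\varphi)\Delta_\Sigma\log b\leq CE .\qedhere
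\]
\end{proof}

\section{Equation for the Inscribed Radius}\label{S:radius}
In this section $M$ is any closed three manifold, and $\Sigma$ is a closed embedded CMC surface which bounds a mean convex region $\Omega$. We take $A$ with respect to the inward normal $\nu$, so $\tr A=H\geq0$.

Let $F(x,t)=\exp_x(t\nu(x))$. The pullback of the ambient metric by $F$ is $dt^2+\gamma_t$, where $\gamma_0$ is the induced metric of $\Sigma$. In a parallel frame, the Jacobi field $dF_{(x,t)}(v)$ equals $v-tAv+O(t^2)|v|$ as long as $tb(x)\leq1$. So we can fix $\delta=\delta(M)\in(0,1)$, smaller than the injectivity radius of $M$, such that
\begin{equation}\label{E:delta}
\tfrac12\gamma_0\leq\gamma_t\leq2\gamma_0\quad\text{at $x$, whenever }0\leq t\,b(x)\leq\delta .
\end{equation}
In particular $F$ is a local diffeomorphism near such a point $(x,t)$.

The {\bf inscribed radius} is the distance to the cut locus of $\Sigma$ in $\Omega$:
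\[
r(x)=\max\{t\geq0:\dist(F(x,t),\Sigma)=t\}.
\]
We use the following standard facts about the cut locus. The function $r$ is positive and continuous. The map $F$ sends $\{0<t\leq r(x)\}$ into $\Omega$ and is injective on $\{0<t<r(x)\}$. If $dF$ is nonsingular at $(x,r(x))$, then there is $y\in\Sigma$, $y\neq x$, with $F(y,r(x))=F(x,r(x))$.

\subsection{Two Distance Functions}
The basic identity concerns the surface on which two distance functions agree. It is proved in the appendix.

\begin{lemma}\label{L:bisector}
Let $d_1,d_2$ be smooth functions near $p\in M$ with $|\nabla d_1|\equiv|\nabla d_2|\equiv1$, $d_1(p)=d_2(p)$ and $\nabla d_1(p)\neq\nabla d_2(p)$. Then $\Gamma=\{d_1=d_2\}$ is a smooth surface near $p$. Let $\gamma_\Gamma$ be its induced metric and let $\rho=d_1|_\Gamma$. Then $\hat\gamma=\gamma_\Gamma-d\rho^2$ is a Riemannian metric, and
\[
\Delta_{\hat\gamma}\rho=\tfrac12(\Delta_Md_1+\Delta_Md_2)\big(1+|d\rho|_{\hat\gamma}^2\big).
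\]
\end{lemma}

For a function $v$ on an open subset of $\Sigma$ with $0\leq vb<\delta$, let $\gamma[v]$ be the metric whose value at $x$ is $\gamma_{v(x)}(x)$, and put $Qv=\Delta_{\gamma[v]}v$. In local coordinates, with $a^{ij}(x,t)=\sqrt{\det\gamma_t}\,\gamma_t^{ij}$,
\begin{equation}\label{E:Q}
\begin{split}
\sqrt{\det\gamma[v]}\;Qv&=\partial_i\big(a^{ij}(x,v)\,v_j\big)\\
&=a^{ij}(x,v)\,v_{ij}+\big((\partial_{x_i}a^{ij})(x,v)+(\partial_ta^{ij})(x,v)\,v_i\big)v_j .
\end{split}
\end{equation}
The second line defines $Qv$ at any point where $v$ has a second order Taylor expansion. We say that $v$ is twice differentiable at such a point.

\begin{theorem}\label{T:radius}
The function $r$ is locally semiconcave on the open set $W=\{rb<\delta\}$. At every point of $W$ where it is twice differentiable,
\begin{equation}\label{E:radius}
Qr\leq-(H+\kappa r)\big(1+|dr|^2_{\gamma[r]}\big).
\end{equation}
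\end{theorem}

\begin{proof}
Let $x_0\in W$, $r_0=r(x_0)$ and $p=F(x_0,r_0)$. By (\ref{E:delta}), $F$ has a local inverse near $(x_0,r_0)$. Let $d_1$ be the $t$-component of this inverse. Choose $y\neq x_0$ with $F(y,r_0)=p$, and put $\sigma(t)=F(y,t)$. Then $\sigma'(r_0)\neq\nabla d_1(p)$, since otherwise the two geodesics would coincide.

\emph{Step 1: upper barriers.} Suppose that $d_2$ is smooth near $p$ and satisfies
\begin{equation}\label{E:admissible}
|\nabla d_2|\equiv1,\quad d_2\geq\dist(\cdot,\Sigma),\quad d_2(p)=r_0,\quad\nabla d_2(p)=\sigma'(r_0).
\end{equation}
At $(x_0,r_0)$ the function $d_2(F(x,t))-t$ vanishes, and its $t$-derivative is $\langle\nabla d_1,\nabla d_2\rangle-1<0$. So its zero set is locally the graph $t=\rho(x)$ of a smooth function with $\rho(x_0)=r_0$. For $t$ slightly larger than $\rho(x)$ we have $\dist(F(x,t),\Sigma)\leq d_2(F(x,t))<t$, and thus $t>r(x)$. Hence $r\leq\rho$ near $x_0$, with equality at $x_0$.

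The image of this graph under $F$ is $\Gamma=\{d_1=d_2\}$, and its induced metric is $\gamma[\rho]+d\rho^2$. Lemma \ref{L:bisector} therefore gives
\begin{equation}\label{E:Qrho}
Q\rho=\tfrac12(\Delta_Md_1+\Delta_Md_2)\big(1+|d\rho|^2_{\gamma[\rho]}\big).
\end{equation}

\emph{Step 2: semiconcavity.} Since $0<r_0<\delta$, the function $d_2=\dist(\cdot,y)$ is smooth near $p$ and satisfies (\ref{E:admissible}). Let $x_0$ range over a compact subset of $W$. The corresponding pairs $(x_0,y)$ form a compact set: they cannot accumulate on the diagonal, because $r$ is continuous and $F$ is locally injective near each $(x_0,r(x_0))$. So $\langle\nabla d_1,\nabla d_2\rangle-1$ is bounded away from zero for these pairs. The barriers of Step 1 are then defined on neighbourhoods of uniform size and have uniformly bounded $C^2$ norms. It follows that $r$ is locally semiconcave on $W$.

\emph{Step 3: a sharper barrier.} We use a version of Calabi's trick. Fix $\eps>0$ and let
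\[
\Sigma'=\big\{F\big(z,-\tfrac\eps2\dist_\Sigma(z,y)^2\big):z\in\Sigma\text{ near }y\big\}.
\]
This surface lies in $M\setminus\Omega$ and is tangent to $\Sigma$ at $y$, where its second fundamental form is $A-\eps\gamma_0$.

We claim that $\Sigma'$ has no focal point on $\sigma((0,r_0])$. Since $\sigma$ minimizes the distance from $\Sigma$ to $p$, the index form $I$ of $\Sigma$ along $\sigma$ is nonnegative on normal fields vanishing at $r_0$. The index form of $\Sigma'$ is $I(V,V)+\eps|V(0)|^2$. A focal point at $t_0\leq r_0$ would give a nonzero Jacobi field $V$ with $V(t_0)=0$ whose extension by zero makes this sum vanish. Then $V(0)=0$ as well. This is impossible, because $r_0$ is less than the injectivity radius of $M$.

So the normal exponential map of $\Sigma'$ has a local inverse near $(y,r_0)$. Let $d_2$ be its $t$-component. Each point $p'$ near $p$ lies in $\Omega$ and is joined to $\Sigma'$ by a geodesic of length $d_2(p')$, which must meet $\Sigma$. Thus $d_2$ satisfies (\ref{E:admissible}).

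Along the two normal geodesics, the Riccati equation gives
\[
(\Delta_Md_k)'=-|\Hess d_k|^2-\Ric(\nabla d_k,\nabla d_k)\leq-\kappa,\qquad k=1,2.
\]
The initial values are $-H$ and $-H+2\eps$. Hence
\[
\tfrac12(\Delta_Md_1+\Delta_Md_2)(p)\leq-(H+\kappa r_0)+\eps .
\]
If $r$ is twice differentiable at $x_0$, then $dr=d\rho$ and $(r_{ij})\leq(\rho_{ij})$ at $x_0$. So $Qr(x_0)\leq Q\rho(x_0)$ by (\ref{E:Q}). Now apply (\ref{E:Qrho}) and let $\eps\to0$.
\end{proof}

\subsection{Stability of the Thin Part}
We integrate (\ref{E:radius}) by the usual argument which shows that a positive supersolution implies stability.

\begin{theorem}\label{T:stable}
Let $0<s\leq\delta$ and assume $H+\kappa s\geq0$. If $\varphi$ is Lipschitz with compact support in $U=\{b<\delta/s\}$, then
\[
\Big(\frac Hs+\kappa\Big)\int_{\{r<s\}}\varphi^2\leq4\int_\Sigma|\nabla\varphi|^2 .
\]
\end{theorem}

\begin{proof}
Let $u=\min\{r,s\}$. Since $U\cap\{r\leq s\}\subset W$, the function $u$ is locally semiconcave on $U$. By Alexandrov's theorem it is twice differentiable almost everywhere, and its distributional Hessian is the pointwise Hessian plus a nonpositive singular measure; see \cite[Chapter 6]{EG}.

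Consider a point of $U$ where $u$ is twice differentiable. If $r<s$ there, then $H+\kappa u\geq0$, and Theorem \ref{T:radius} gives $Qu\leq-(H+\kappa u)$. If $r\geq s$, then $u$ attains its maximum there, and $Qu\leq0$.

The coefficients $a^{ij}(x,u(x))$ are locally Lipschitz and positive definite. So (\ref{E:Q}) holds for $u$ as an identity of measures, and the singular part of this measure is nonpositive. Let $\hat\gamma=\gamma[u]$, with area measure $\hat\mu$. For every Lipschitz $\zeta\geq0$ with compact support in $U$ we obtain
\[
\int_{\{r<s\}}(H+\kappa u)\zeta\,d\hat\mu\leq\int_U\langle d\zeta,du\rangle_{\hat\gamma}\,d\hat\mu .
\]
Take $\zeta=\varphi^2/u$. Then
\[
\langle d\zeta,du\rangle_{\hat\gamma}=2\frac\varphi u\langle d\varphi,du\rangle_{\hat\gamma}-\frac{\varphi^2}{u^2}|du|^2_{\hat\gamma}\leq|d\varphi|^2_{\hat\gamma},
\]
and $(H+\kappa u)/u\geq H/s+\kappa\geq0$. Finally, if $\mu$ is the area measure of $\Sigma$, then (\ref{E:delta}) gives $d\hat\mu\geq\frac12d\mu$ and $|d\varphi|^2_{\hat\gamma}\,d\hat\mu\leq2|\nabla\varphi|^2d\mu$.
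\end{proof}

\section{Area Estimate}\label{S:area}
We now combine the two previous sections.

\begin{lemma}\label{L:master}
Suppose that $\Sigma$ bounds a mean convex region $\Omega$. Let $0<s\leq\delta$ with $H+\kappa s>0$, let $T>0$, and put
\[
\eta=s^2e^{2T}+\frac1{T(H/s+\kappa)} .
\]
Then
\begin{equation}\label{E:master}
|\{r<s\}|\leq C\eta E\qquad\text{and}\qquad|\Sigma|\leq\frac{2|\Omega|}s+C\eta E .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Lambda=\delta e^{-T}/(2s)$. We divide $\Sigma$ into three sets. First,
\[
|\{b>\Lambda\}|\leq\Lambda^{-2}E\leq Cs^2e^{2T}E .
\]
Second, the function $\varphi$ of Lemma \ref{L:cutoff} is supported in $\{b\leq\delta/(2s)\}$, so Theorem \ref{T:stable} gives
\[
|\{b\leq\Lambda,\ r<s\}|\leq\int_{\{r<s\}}\varphi^2\leq\frac{CE}{T(H/s+\kappa)} .
\]
Third, let $Z=\{b\leq\Lambda,\ r\geq s\}$. The map $F$ sends $Z\times(0,s)$ injectively into $\Omega$, with Jacobian at least $\frac12$ by (\ref{E:delta}). Hence $|Z|\leq2|\Omega|/s$.
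\end{proof}

\subsection{Positive Mean Curvature}
For Theorem \ref{T:general} a cutoff of fixed width is enough.

\begin{proof}[Proof of Theorem \ref{T:general}]
Let $s_1=c_1H/(1+H^2)$, where $c_1=c_1(M)\leq1$ is small, and let $0<s\leq s_1$. Then $s\leq c_1$ and $H/s\geq1/c_1$, so we may assume that $s\leq\delta$ and $H/s+\kappa\geq H/(2s)$. Moreover $s^2\leq s/H$. With $T=1$ we get $\eta\leq Cs/H$, and (\ref{E:master}) and (\ref{E:GB}) give
\[
|\Sigma|\leq\frac{2|\Omega|}s+\frac{Cs}H\big((1+H^2)|\Sigma|+g\big)\leq\frac{2|\Omega|}s+Cc_1|\Sigma|+\frac{Csg}H .
\]
Here $C$ does not depend on $c_1$. Fix $c_1$ so that $Cc_1\leq\frac12$. Then
\[
|\Sigma|\leq\frac{4|\Omega|}s+\frac{Csg}H\qquad\text{for all }0<s\leq s_1 .
\]
Take $s=\min\{s_1,\sqrt{H|\Omega|/g}\}$, or $s=s_1$ if $g=0$.
\end{proof}

\subsection{Positive Ricci Curvature}
From now on $\kappa>0$. We first find the region $\Omega$, using the argument of Frankel \cite{Fra}.

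\begin{lemma}\label{L:region}
If $M$ is simply connected, then every closed embedded CMC surface $\Sigma\subset M$ bounds a mean convex region. If $H=0$, then $\Sigma$ is connected and either side is such a region.
\end{lemma}

\begin{proof}
Each component $\Sigma_j$ of $\Sigma$ divides $M$ into two connected open sets. Let $\Omega_j$ be the one into which the mean curvature vector $\mathbf H$ points, or either one if $H=0$.

Suppose that another component $\Sigma_k$ lies in $\Omega_j$. Let $\sigma:[0,\ell]\to M$ be a shortest unit speed geodesic from $\Sigma_j$ to $\Sigma_k$. It starts into $\Omega_j$. Summing the second variation of length over two orthonormal parallel normal fields gives
\[
0\leq-\int_0^\ell\Ric(\sigma',\sigma')-\langle\mathbf H,\sigma'(0)\rangle+\langle\mathbf H,\sigma'(\ell)\rangle\leq-\kappa\ell-H+H<0,
\]
which is absurd. So $\Omega_j$ contains no other component. When $H=0$ this applies to both sides, and $\Sigma$ is connected.

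In general, for $j\neq k$ the connected set $\overline\Omega_j$ misses $\Sigma_k$ and contains $\Sigma_j$, which lies outside $\Omega_k$. So the sets $\overline\Omega_j$ are disjoint, and we take $\Omega=\bigcup_j\Omega_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:area}]
By Myers' theorem the universal cover of $M$ has finite degree $n$. The preimage of $\Sigma$ has area $n|\Sigma|$ and genus at most $ng$. Since $g/\log(2+g)$ is increasing in $g$, we may assume that $M$ is simply connected. Then $\Sigma$ bounds a mean convex region $\Omega$, and $|\Omega|\leq|M|$. We will use the elementary inequality
\begin{equation}\label{E:elem}
\sqrt{2+g}\leq C\Big(1+\frac g{\log(2+g)}\Big).
\end{equation}

If $H\geq1$, Theorem \ref{T:general} gives $|\Sigma|\leq C(H+\sqrt{g/H})$. Together with (\ref{E:elem}) this implies (\ref{E:area}).

Suppose $H\leq1$. For $s\leq\min\{\delta,e^{-2}\}$ we apply Lemma \ref{L:master} with $T=\frac12\log(1/s)$. Then
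\begin{equation}\label{E:eta}
\eta=s+\frac2{(H/s+\kappa)\log(1/s)}\leq C\min\Big\{\frac1{\log(1/s)},\ \frac sH\Big\},
\end{equation}
where the first bound uses $\kappa>0$. By (\ref{E:GB}) we have $E\leq C(|\Sigma|+g)$. Since $\eta\to0$ as $s\to0$, uniformly in $H$, there is $s_0=s_0(M)<1$ such that for $s\leq s_0$ the multiple of $|\Sigma|$ on the right of (\ref{E:master}) can be absorbed. This leaves
\[
|\Sigma|\leq\frac Cs+Cg\min\Big\{\frac1{\log(1/s)},\ \frac sH\Big\}\qquad\text{for all }0<s\leq s_0 .
\]
The choice $s=s_0/\sqrt{2+g}$ and (\ref{E:elem}) give $|\Sigma|\leq C(1+g/\log(2+g))$. If $H>0$ and $g>0$, the choice $s=\min\{s_0,\sqrt{H/g}\}$ gives $|\Sigma|\leq C(1+\sqrt{g/H})$. These two bounds prove (\ref{E:area}).
\end{proof}

The same estimates control the total curvature, and they show that the mean convex side cannot collapse.

\begin{corollary}\label{C:noncollapse}
Let $M$ have positive Ricci curvature. Every closed embedded CMC surface which bounds a mean convex region satisfies $\int_\Sigma|A|^2\leq C(1+H^3+g)$, and
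\[
|\{r<s\}|\leq\frac{C(1+H^3+g)}{\log(1/s)}\qquad\text{for }0<s\leq\min\{\delta,e^{-2}\}.
\]
\end{corollary}

\begin{proof}
Insert (\ref{E:area}) into (\ref{E:GB}). Using $H^2\sqrt{g/H}\leq H^3+g$ when $H\geq1$, we get $E\leq C(1+H^3+g)$. Now apply the first inequality in (\ref{E:master}) with $T=\frac12\log(1/s)$. The bound $\eta\leq C/\log(1/s)$ in (\ref{E:eta}) holds for every $H\geq0$.
\end{proof}

\section{Compactness Theorem}\label{S:compact}
The passage from an area bound to convergence is due to Sun. We use it in the following form.

\begin{theorem}[{\cite[Theorem 1.1 and section 4]{Sun}}]\label{T:Sun}
Let $M$ be a closed three manifold with positive Ricci curvature. Let $\Sigma_i$ be closed connected embedded CMC surfaces with uniformly bounded mean curvature, genus and area. Then a subsequence converges smoothly and graphically, away from a finite set $\mc S$, to a closed smoothly immersed CMC surface $\Sigma$, and (a) or (b) of Theorem \ref{T:main} holds.
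\end{theorem}

\begin{proof}[Proof of Theorem \ref{T:main}]
By Theorem \ref{T:area} the areas of $\Sigma_i$ are uniformly bounded, so Theorem \ref{T:Sun} applies. It remains to prove the last assertion.

Let $M$ be simply connected and assume (b). Choose a small disk $D\subset\Sigma\setminus\mc S$ and a thin normal cylinder over it. For large $i$, the surface $\Sigma_i$ meets this cylinder in two graphs, both converging smoothly to $D$. Let $\Omega_i$ be the mean convex region bounded by $\Sigma_i$. If $H_i=0$, we choose the side which contains the slab between the two graphs.

Suppose that this slab lies in $\Omega_i$ for infinitely many $i$. Over a smaller disk, the inward normal geodesics from one graph reach the other after a length tending uniformly to zero. So the inscribed radius of $\Sigma_i$ tends to zero uniformly on sets whose areas are bounded below. This contradicts Corollary \ref{C:noncollapse}.

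Thus, for large $i$, we have $H_i>0$ and the two outer parts of the cylinder lie in $\Omega_i$. By Lemma \ref{L:region}, $M\setminus\Sigma$ has two components, and each of them meets the cylinder. A compact connected subset of either component is disjoint from $\Sigma_i$ for large $i$. Therefore every compact subset of $M\setminus\Sigma$ eventually lies in $\Omega_i$, and $|\Omega_i|\to|M|$.
\end{proof}

\section{Examples}\label{S:examples}
In this section we discuss how far the results are optimal.

\begin{example}
{\bf The hypotheses of Theorem \ref{T:main}:} Shrinking geodesic spheres in $\mb S^3$ show that the bound on $H$ is needed. Lawson \cite{Law} constructed embedded minimal surfaces $\xi_{m,m}\subset\mb S^3$ of genus $m^2$, whose areas are of order $m$, and immersed minimal tori of arbitrarily large area. So the genus bound and embeddedness are needed. Every flat three torus contains embedded minimal surfaces of genus three with arbitrarily large area, by Traizet \cite{Tra}. So $\Ric>0$ cannot be weakened to $\Ric\geq0$.

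Alternative (b) does occur. As noted in \cite{BST}, geodesic spheres in $\mb{RP}^3$ whose radii increase to $\pi/2$ converge to $\mb{RP}^2$ with multiplicity two. See Mazurowski \cite{Maz} for CMC doublings of two-sided minimal surfaces.
\end{example}

\begin{example}
{\bf Dependence on $H$:} For large $H$, the round $\mb S^3$ contains at least $cH^3$ disjoint geodesic spheres of mean curvature $H$. Their union has genus zero and area at least $cH$. So the term $H$ in (\ref{E:area}) is sharp in the class of possibly disconnected surfaces. More generally, if $\Ric\geq0$ and $H\geq1$, then the inequality of Ros \cite{Ros} and Theorem \ref{T:general} give the two-sided bound
\[
\tfrac32H|\Omega|\leq|\Sigma|\leq C\big(H|\Omega|+gH^{-2}\big).
\]

The term $|\Omega|/H$ in (\ref{E:general}) is also sharp. Suppose $M$ contains a warped product $dt^2+\cosh^2t\,g_{\mb S^2}$ near $t=0$, and let $\Omega=\{|t|<\tau\}$. As $\tau\to0$, both $H$ and $|\Omega|$ are of order $\tau$, while $|\partial\Omega|\to8\pi$.
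\end{example}

The surfaces $\xi_{m,m}$ show that the growth in the genus in Theorem \ref{T:area} cannot be slower than $\sqrt g$. We expect that they are extremal.

\begin{conjecture}\label{C:sqrt}
If $M$ has positive Ricci curvature, then every closed embedded CMC surface in $M$ satisfies $|\Sigma|\leq C(M)(1+H+\sqrt g)$.
\end{conjecture}

For each $H_1>0$, Theorem \ref{T:area} proves this inequality in the range $H\geq H_1$, with a constant depending also on $H_1$. For minimal surfaces the gap between $\sqrt g$ and $g/\log g$ remains open.

\section*{Appendix: Equidistant Surface of Two Distance Functions}
\begin{proof}[Proof of Lemma \ref{L:bisector}]
The vector $N=\nabla d_1-\nabla d_2$ does not vanish near $p$, so $\Gamma$ is a smooth surface with normal $N$. Let $h=\frac12(d_1+d_2)$. Then $\langle\nabla h,N\rangle=\frac12(|\nabla d_1|^2-|\nabla d_2|^2)=0$, so $\nabla h$ is tangent to $\Gamma$. Since $\rho=h|_\Gamma$, the second fundamental form of $\Gamma$ does not enter the Hessian of $\rho$:
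\[
\Hess_{\gamma_\Gamma}\rho=\tfrac12(\Hess d_1+\Hess d_2)|_{T\Gamma}.
\]

For $k=1,2$ let $P_k:T\Gamma\to(\nabla d_k)^\perp$ be the orthogonal projection. It is an isomorphism, because $|\langle\nabla d_k,N\rangle|=1-\langle\nabla d_1,\nabla d_2\rangle>0$. For $v\in T\Gamma$ we have $\langle v,\nabla d_k\rangle=d\rho(v)$, and hence
\[
|P_kv|^2=|v|^2-d\rho(v)^2=\hat\gamma(v,v).
\]
So $\hat\gamma$ is positive definite, and both $P_1$ and $P_2$ are isometries with respect to it. Since $|\nabla d_k|\equiv1$, we have $\Hess d_k(\nabla d_k,\cdot)=0$, and so $\Hess d_k(v,v)=\Hess d_k(P_kv,P_kv)$. Taking the trace with respect to $\hat\gamma$ gives
\[
\tr_{\hat\gamma}\Hess_{\gamma_\Gamma}\rho=\tfrac12(\Delta_Md_1+\Delta_Md_2).
\]

Finally, $\gamma_\Gamma=\hat\gamma+d\rho^2$ is the metric of the graph of $\rho$ over $(\Gamma,\hat\gamma)$. Its Levi-Civita connection is related to the connection $\hat\nabla$ of $\hat\gamma$ by
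\[
\nabla^\Gamma_XY=\hat\nabla_XY+\frac{\Hess_{\hat\gamma}\rho(X,Y)}{1+|d\rho|^2_{\hat\gamma}}\,\hat\nabla\rho .
\]
Therefore $\Hess_{\gamma_\Gamma}\rho=(1+|d\rho|^2_{\hat\gamma})^{-1}\Hess_{\hat\gamma}\rho$, and the lemma follows.
\end{proof}

\end{document}
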